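\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage{enumitem}
\usepackage[bookmarks=false]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{mthm}{Theorem}
\renewcommand{\themthm}{\Alph{mthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\Creg}{\mathcal{C}_{\mathrm{reg}}}
\newcommand{\eps}{\varepsilon}
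\newcommand{\act}{\curvearrowright}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\id}{\operatorname{id}}
\newcommand{\SL}{\operatorname{SL}}

\begin{document}

\title[Stable decompositions and cancellation in measure equivalence]{Stable decompositions and cancellation\\ in measure equivalence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for arbitrary countable groups $\Gamma$ and $\Lambda$, the products $\Gamma\times\Z$ and $\Lambda\times\Z$ are measure equivalent only in the obvious cases: either $\Gamma$ and $\Lambda$ are measure equivalent, or one of them is measure equivalent to the product of the other with $\Z$. Stable decompositions are thus always unique in measure equivalence. The proof rests on a characterization, free of central sequences, of the groups that are measure equivalent to their own product with $\Z$. We also show that acylindrically hyperbolic direct factors can be cancelled without exception.
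\end{abstract}

\maketitle

\section{Introduction and statement of the main results}

A \textit{coupling} of two countable groups $\Gamma$ and $\Lambda$ is a nonzero standard $\sigma$-finite measure space with commuting, free, measure preserving actions of $\Gamma$ and $\Lambda$, each having a fundamental domain of finite measure. If a coupling exists, the groups are called \textit{measure equivalent}, and we write $\Gamma\sim\Lambda$. This happens exactly when they have free probability measure preserving (p.m.p.) actions which are stably orbit equivalent \cite{Fu99b}. Measure equivalence respects direct products, and every infinite amenable group is measure equivalent to $\Z$ \cite{OW80}. The passage from $\Gamma$ to $\Gamma\times\Z$ is therefore the counterpart for groups of the stabilization $\cR\mapsto\cR\times\cR_{hyp}$ of Jones and Schmidt \cite{JS87}, where $\cR_{hyp}$ is the ergodic hyperfinite equivalence relation of type II$_1$.

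How much information does stabilization destroy? Suppose that $\cR$ and $\cS$ are ergodic p.m.p.\ equivalence relations with $\cR\times\cR_{hyp}\cong\cS\times\cR_{hyp}$. One would like to conclude that $\cS$ is either stably isomorphic to $\cR$, or isomorphic to $\cR\times\cR_{hyp}$. Following Popa's theorem on McDuff decompositions \cite[Theorem~5.1]{Po06}, this was proved by Ioana and Spaas when $\cR$ is strongly ergodic \cite[Theorem~G]{IS18}, and by Spaas when the full group of $\cR$ has no non-trivial central sequence \cite[Theorem~A]{Sp21}. Both proofs work by locating central sequences, and in terms of groups both concern product actions.

For the corresponding question in measure equivalence, all actions of $\Gamma\times\Z$ have to be considered. Monod and Shalom \cite{MS06} showed that $\Gamma\times\Z\sim\Lambda\times\Z$ implies $\Gamma\sim\Lambda$ if both groups are torsion-free and belong to their class $\Creg$, defined by the condition $H^2_b(\Gamma,\ell^2\Gamma)\neq0$. Later factorization theorems, such as those in \cite{Sa09,Dr22,IT25}, likewise rely on some form of negative curvature of the factors to be recovered. We answer the question for all countable groups.

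\begin{definition}
A countable group $\Gamma$ \textit{absorbs $\Z$} if $\Gamma\sim\Gamma\times\Z$.
\end{definition}

We call a coupling \textit{free}, respectively \textit{ergodic}, if the action of the product of the two groups is. Any two measure equivalent groups have a free ergodic coupling.

\begin{mthm}\label{mthm:cancel}
Let $\Gamma$ and $\Lambda$ be countable groups, and let $A$ and $B$ be countably infinite amenable groups. Then $\Gamma\times A\sim\Lambda\times B$ if and only if at least one of the following holds:
\begin{enumerate}[nolistsep]
\item $\Gamma\sim\Lambda$,
\item $\Gamma\sim\Lambda\times\Z$,
\item $\Lambda\sim\Gamma\times\Z$.
\end{enumerate}
More precisely, suppose that neither $\Gamma$ nor $\Lambda$ absorbs $\Z$. Then for every free ergodic coupling $\Omega$ of $\Gamma\times A$ and $\Lambda\times B$, the quotient $\Omega/A$ is a coupling of $\Gamma$ and $\Lambda$.
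\end{mthm}

By analogy with \cite{IS18,Sp21}, call an equivalence $G\sim\Gamma\times\Z$ a \textit{stable decomposition} of $G$ if $\Gamma$ does not absorb $\Z$. Theorem~\ref{mthm:cancel} says that such a $\Gamma$ is always unique up to measure equivalence. In particular, stabilization is at most two-to-one on measure equivalence classes. Many familiar properties exclude absorption.

\begin{corollary}\label{cor:examples}
Suppose that each of $\Gamma$ and $\Lambda$ has property \textup{(T)}, or has a nonzero $\ell^2$-Betti number, or is properly proximal in the sense of \cite{BIP18}. If $\Gamma\times\Z\sim\Lambda\times\Z$, then $\Gamma\sim\Lambda$.
\end{corollary}
\begin{proof}
The three properties are measure equivalence invariants, by \cite{Fu99a}, \cite{Ga02} and \cite{IPR19} respectively, and a direct product with $\Z$ has none of them. So neither group absorbs $\Z$.
\end{proof}

The corollary covers groups with an infinite amenable radical, such as $\Z^2\rtimes\SL_2(\Z)$ and $(\Z/2\Z)\wr\bF_n$ for $n\geq2$. For these, dividing $\Gamma\times\Z$ by its amenable radical would also discard a part of $\Gamma$.

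\begin{remark}\label{rk:Caprace}
The problem for groups cannot be reduced to product actions. By an example of Caprace \cite[Section~5.C]{DTW18}, the group $\Gamma=\SL_3(\bF_p[t^{-1}])\ltimes\bF_p[t,t^{-1}]^3$ is not inner amenable, although $\Gamma\sim\Lambda\times\Z$ for $\Lambda=\SL_3(\bF_p[t^{-1}])\ltimes\bF_p[t^{-1}]^3$. Here $\bF_p$ is the field with $p$ elements. The group $\Lambda$ is ICC and has property (T), so it is not inner amenable either. We thus have $\Gamma\times\Z\sim\Lambda\times\Z$ and $\Gamma\not\sim\Lambda$, while no free ergodic action of $\Gamma$ or $\Lambda$ has non-trivial central sequences in its full group. By \cite[Theorem~A]{Sp21}, this equivalence is not realized by product actions. The example also shows that central sequences for actions of $\Gamma$ do not detect whether $\Gamma$ absorbs $\Z$.
\end{remark}

Absorption is usually established by constructing an action which is stable in the sense of Jones and Schmidt, as was done by Kida for Baumslag--Solitar groups and for central extensions without relative property (T) \cite{Ki12,Ki13}, and by Tucker-Drob in \cite{TD14}. Groups with a stable action are inner amenable, so Remark~\ref{rk:Caprace} shows that we need a different criterion. This is the first ingredient of our proof.

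\begin{mthm}\label{mthm:absorb}
For a countable group $\Gamma$, the following are equivalent.
\begin{enumerate}[nolistsep]
\item $\Gamma$ absorbs $\Z$.
\item There exist a p.m.p.\ action $\Gamma\act(X,\mu)$, a countable group $\Lambda$, a countable amenable group $B$, and a cocycle $(q,r):\Gamma\times X\to\Lambda\times B$ such that
\begin{enumerate}[nolistsep]
\item $\{g\in\Gamma\mid q(g,x)=e,\ r(g,x)=e\}$ is finite for almost every $x$, and
\item $\{g\in\Gamma\mid q(g,x)=e\}$ is infinite for $x$ in a set of positive measure.
\end{enumerate}
\end{enumerate}
\end{mthm}

Cocycles with finite kernel are, up to finite stabilizers, the measure equivalence embeddings of \cite{BV22}. So if $\Gamma$ does not absorb $\Z$, the amenable coordinate can be dropped from any embedding of $\Gamma$ into $\Lambda\times B$. To prove Theorem~\ref{mthm:absorb}, we run a back-and-forth argument in the spirit of Dye's theorem \cite{Dy59} inside all classes of $\ker q$ at once. Randomized choices ensure that neighbouring classes are treated in almost the same way.

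Given a coupling $\Omega$ of $\Gamma\times A$ and $\Lambda\times B$, Theorem~\ref{mthm:absorb} shows that $\Lambda\times A$ has a fundamental domain unless $\Lambda$ absorbs $\Z$. The second ingredient is Proposition~\ref{prop:covolume}, which deals with the case where this domain has infinite measure. There we displace the $\Gamma$-orbits in the direction of $A$, at larger and larger scales, so that more and more of their points acquire the same $\Lambda$-coordinate. The limit is a cocycle to which Theorem~\ref{mthm:absorb} applies again, this time for $\Gamma$.

The exceptional cases of Theorem~\ref{mthm:cancel} disappear for negatively curved factors. Our last result is a much shorter consequence of the bounded cohomology method of \cite{MS06}. Its hypothesis concerns only the factor that is cancelled.

\begin{mthm}\label{mthm:Creg}
Let $K$ be a countable group in $\Creg$, and let $\Gamma$ and $\Lambda$ be arbitrary countable groups. If $\Gamma\times K\sim\Lambda\times K$, then $\Gamma\sim\Lambda$.
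\end{mthm}

\begin{corollary}\label{cor:mixed}
Let $K$ be measure equivalent to a finite direct product of groups, each of which is amenable or in $\Creg$. If $\Gamma\times K\sim\Lambda\times K$, then one of the alternatives \textup{(1)--(3)} of Theorem~\ref{mthm:cancel} holds.
\end{corollary}
\begin{proof}
Remove the factors in $\Creg$ one at a time using Theorem~\ref{mthm:Creg}. If the remaining amenable factor is finite, then (1) holds. Otherwise apply Theorem~\ref{mthm:cancel}.
\end{proof}

Acylindrically hyperbolic groups belong to $\Creg$ (see \cite{HO13,Os16}). Hence Corollary~\ref{cor:mixed} applies to every hyperbolic group and every right-angled Artin group $K$. Some restriction on $K$ is necessary, as one sees by taking $K=\bigoplus_\N\Lambda$ with $\Lambda$ non-amenable and $\Gamma$ trivial.

\subsection*{Organization of the paper}
Section~\ref{sec:prelim} fixes notation and recalls a sampling lemma. Theorem~\ref{mthm:absorb} is proved in Section~\ref{sec:absorb}, Theorem~\ref{mthm:cancel} in Section~\ref{sec:couplings}, and Theorem~\ref{mthm:Creg} in Section~\ref{sec:Creg}.

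\section{Preliminaries}\label{sec:prelim}

All groups are countable, all measure spaces are standard, all maps are measurable, and null sets are ignored.

\subsection{Equivalence relations and cocycles}\label{ssec:cocycles}
If $\cE$ is a countable p.m.p.\ equivalence relation, we write $[x]_\cE$ for the class of $x$ and $[\cE]$ for the full group. If the classes are finite, then averaging over classes is the conditional expectation onto the $\cE$-invariant functions, and in particular it preserves integrals. By Poincar\'e recurrence, a set which meets only infinite classes, each in finitely many points, is null. Consequently, a set which meets only classes with at least $N$ points, each in at most $j$ points, has measure at most $j/N$.

Let $\Gamma\act(X,\mu)$ be a p.m.p.\ action. A \textit{cocycle} is a map $c:\Gamma\times X\to\Lambda$ with $c(g'g,x)=c(g',gx)c(g,x)$. When the action is free, we also write $c(gx,x)$ for $c(g,x)$, and we put
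\[
\ker c\coloneqq\{(gx,x)\mid c(g,x)=e\}.
\]
This is a subequivalence relation of the orbit relation, which we call \textit{finite} if almost all its classes are. For $x\in X$ and $h\in\Lambda$, the set $\{y\in\Gamma x\mid c(y,x)=h\}$ is either empty or a single class of $\ker c$.

\begin{lemma}\label{lem:kernel}
Let $c:\Gamma\times X\to\Lambda$ be a cocycle over a free p.m.p.\ action, and put $\cK=\ker c$. Let $g\in\Gamma$, $h\in\Lambda$, and $E=\{x\mid c(g,x)=h\}$. Then for $x\in E$, the element $g$ maps $E\cap[x]_\cK$ bijectively onto $gE\cap[gx]_\cK$. Moreover, the union of the infinite $\cK$-classes is $\Gamma$-invariant.
\end{lemma}
\begin{proof}
For $x,y\in E$ in the same orbit we have $c(gy,gx)=h\,c(y,x)\,h^{-1}$, which gives the first claim. For almost every $x\in E$ with an infinite class, $E\cap[x]_\cK$ is infinite by recurrence, so $[gx]_\cK$ is infinite as well. Letting $g$ and $h$ vary gives the second claim.
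\end{proof}

\subsection{Couplings}\label{ssec:couplings}
A free measure preserving action of a group $G$ on a $\sigma$-finite space $(\Omega,\mu)$ is \textit{smooth} if it has a fundamental domain. The quotient $\Omega/G$ then carries the measure of any such domain, still denoted by $\mu$. For a smooth action, every set of finite measure meets almost every orbit in a finite set. Conversely, the action is smooth if $\Omega$ is covered by countably many sets, each of which meets almost every orbit in a finite set.

Let $\Omega$ be a coupling of $\Gamma$ and $\Lambda$. Taking the product with a free p.m.p.\ action of $\Gamma\times\Lambda$, and then an ergodic component, produces a free ergodic coupling (see \cite[Section~2]{Fu99a}). If $X\subset\Omega$ is a fundamental domain for $\Lambda$, we let $c(g,x)$ be the unique element of $\Lambda$ with $c(g,x)gx\in X$. The maps $x\mapsto c(g,x)gx$ form a measure preserving action of $\Gamma$ on $X$, called the \textit{induced action}, and $c$ is a cocycle over it. If the coupling is free, then so is the induced action, and $\ker c$ is finite because $X$ has finite measure and $\Gamma\act\Omega$ is smooth.

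\subsection{Almost invariant functions}\label{ssec:odometer}
Throughout, $D=\bigoplus_\N\Z/2\Z$ acts by translation on $Y=\prod_\N\Z/2\Z$ with its Haar measure, and $D_n<D$ is the subgroup of order $2^n$ supported on the first $n$ coordinates. For $y\in Y$ we write $y_{\leq n}$, $y_{(m,n]}$ and $y_{>n}$ for the corresponding strings of coordinates. By \cite{Dy59,OW80}, every infinite amenable group has a free p.m.p.\ action on $Y$ with the same orbits as $D$.

Let $G\act(X,\mu)$ be p.m.p., $F\subset G$ finite, and $\eps>0$. A map $f$ from $X$ to a standard Borel space is \textit{$(F,\eps)$-invariant} if
\[
\mu(\{x\mid f(gx)\neq f(x)\})\leq\eps\quad\text{for all }g\in F.
\]
A sequence $(f_i)_i$ is \textit{asymptotically $G$-invariant} if $\mu(\{f_i\circ g\neq f_i\})\to0$ for every $g\in G$. If $f$ and $f'$ are $(F,\eps)$-invariant, then so is any function of $f$, and the pair $(f,f')$ is $(F,2\eps)$-invariant.

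\subsection{Correlated sampling}\label{ssec:sampling}
Let $I$ be a finite set and let $(\xi_t)_{t\in I}$ be independent exponential random variables of mean $1$. For a probability measure $p$ on $I$, let $S(p)$ be the element $t\in I$ that minimizes $\xi_t/p(t)$, ties being broken by a fixed order. We call the random map $S$ a \textit{selector} on $I$. The following lemma is well known, see \cite{KT02,AS19}. Norms of measures are always $\ell^1$-norms.

\begin{lemma}\label{lem:sampling}
The element $S(p)$ has law $p$, and $\min_t\xi_t/p(t)$ is exponential of mean $1$. For any two probability measures $p,p'$ on $I$ we have $\bP(S(p)\neq S(p'))\leq\norm{p-p'}$.
\end{lemma}
\begin{proof}
The first two assertions hold because the $\xi_t/p(t)$ are independent exponential variables with rates $p(t)$. If $p(s),p'(s)>0$, conditioning on $\xi_s$ gives
\[
\bP(S(p)=S(p')=s)=\Big(\sum_t\max\Big\{\frac{p(t)}{p(s)},\frac{p'(t)}{p'(s)}\Big\}\Big)^{-1}\geq\frac{\min\{p(s),p'(s)\}}{\sum_t\max\{p(t),p'(t)\}}.
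\]
With $d=\frac12\norm{p-p'}$, the sum of the right hand sides over $s$ is $\frac{1-d}{1+d}\geq1-2d$.
\end{proof}

\section{Groups that absorb the integers}\label{sec:absorb}

In this section we prove Theorem~\ref{mthm:absorb}. At the end of the section, its condition (2) will be reduced to the following situation.

\begin{notation}\label{not:absorb}
Let $\Gamma\act X_0$ be a free p.m.p.\ action and $q:\Gamma\times X_0\to\Lambda$ a cocycle such that almost every class of $\cK_0\coloneqq\ker q$ is infinite. Let $\beta:X_0\to Y$ be a map which is finite-to-one on almost every $\cK_0$-class and satisfies $\beta(gx)\in D+\beta(x)$ for $g\in\Gamma$.

Consider the product action of $G\coloneqq\Gamma\times D$ on $(X,\mu)\coloneqq X_0\times Y$, and let $\alpha:X\to Y$ be the second projection. We view $\beta$ as a map on $X$, and $q$ as a cocycle for $G\act X$ which depends on neither $D$ nor $Y$. Its kernel is denoted by $\cK$. Finally, put $t_n\coloneqq(\alpha_{>n},\beta_{>n})$.
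\end{notation}

Each $t_n$ is finite-to-one on $\cK$-classes, and the sequence $(t_n)_n$ is asymptotically $G$-invariant. We will construct elements of $[\cK]$ which, in the limit, carry $\Gamma$-orbits onto $G$-orbits.

A \textit{pattern} is a pair $(u,v)$ of maps on $X$ such that $u$ is finite-to-one on $\cK$-classes and $v$ has finite range. To a pattern we attach the following data.
\begin{itemize}
\item The \textit{cell} of $x$ is the finite set $C(x)=\{y\in[x]_\cK\mid u(y)=u(x)\}$.
\item $p_x$ is the distribution of $v$ on $C(x)$, for the uniform measure on $C(x)$.
\item $n(x)$ is the number of $y\in C(x)$ with $v(y)=v(x)$.
\item For $h\in\Lambda$, the set $\{y\in Gx\mid q(y,x)=h,\ u(y)=u(x)\}$ is either empty or a cell $C(y)$. We put $\Delta_h(x)=2$ in the first case and $\Delta_h(x)=\norm{p_y-p_x}$ in the second.
\end{itemize}
If $\pi\in[\cK]$, then $q(\pi y,\pi x)=q(y,x)$. Therefore
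\begin{equation}\label{eq:natural}
\text{the pattern }(u,v)\circ\pi\text{ has the data }n\circ\pi\text{ and }\Delta_h\circ\pi.
\end{equation}
We also let $X_h\coloneqq\{x\mid q(g,x)=h\text{ for some }g\in G\}$. This set is $\cK$-invariant, and in its definition one may take $g\in\Gamma$.

The next lemma extracts from almost invariance two consequences which, by \eqref{eq:natural}, survive an arbitrary permutation of each $\cK$-class.

\begin{lemma}\label{lem:statistics}
Let $(u_i,v_i)_i$ be an asymptotically $\Gamma$-invariant sequence of patterns, with data $n_i$ and $\Delta_{h,i}$. Then $n_i\to\infty$ in measure, and $\int_{X_h}\Delta_{h,i}\,d\mu\to0$ for every $h\in\Lambda$.
\end{lemma}
\begin{proof}
Write $f_i=(u_i,v_i)$. Given $N$ and $\delta>0$, there is a finite set $F\subset\Gamma$ such that for $x$ outside a set of measure $\delta$, at least $N$ elements $g\in F$ satisfy $q(g,x)=e$. If in addition $f_i(gx)=f_i(x)$ for all $g\in F$, then $n_i(x)\geq N$. This proves the first assertion.

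Let $\bar Q_i$ be the operator of averaging over the cells of $f_i$, and $Q_i$ the operator of averaging over the level sets of $v_i$ inside these cells. We claim that
\begin{equation}\label{eq:ergodic}
\norm{Q_i\varphi-\bar Q_i\varphi}_1\to0\quad\text{for all }\varphi\in L^\infty(X_0)\subset L^\infty(X).
\end{equation}
If $\varphi$ is $\cK_0$-invariant, then it is $\cK$-invariant on $X$ and the difference vanishes. Next let $\varphi=\psi-\psi\circ\theta$, with $\psi\in L^\infty(X_0)$ and $\theta\in[\cK_0]$. We let $\theta$ act on $X$ as $\theta\times\id$. For every $\chi$ with $Q_i\chi=\chi$ and $|\chi|\leq1$,
\[
\Big|\int\chi\varphi\,d\mu\Big|=\Big|\int(\chi\circ\theta-\chi)\,(\psi\circ\theta)\,d\mu\Big|\leq2\norm{\psi}_\infty\,\mu(\{f_i\circ\theta\neq f_i\}).
\]
The right hand side tends to $0$, since $\theta$ is piecewise given by elements of $\Gamma$. Hence $Q_i\varphi\to0$ in $L^1$, and also $\bar Q_i\varphi=\bar Q_iQ_i\varphi\to0$. Functions of these two kinds span a dense subspace of $L^2(X_0)$, so \eqref{eq:ergodic} follows.

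Now fix $g\in\Gamma$ and $h\in\Lambda$, and let $E=\{x\mid q(g,x)=h\}$. We drop the index $i$. For $x\in E$, let $p_x^E$ be the distribution of $v$ on $C(x)\cap E$, and define $p_x^{gE}$ similarly for $x\in gE$. Computing in each cell separately gives
\[
\int_E\norm{p^E_x-p_x}\,d\mu(x)=\norm{Q1_E-\bar Q1_E}_1,
\]
and the same identity holds for $gE$. Both quantities tend to $0$ by \eqref{eq:ergodic}.

By Lemma~\ref{lem:kernel}, for $x\in E$ the measure $p^{gE}_{gx}$ is the distribution of $v\circ g$ on
\[
C'(x)\coloneqq\{y\in E\cap[x]_\cK\mid u(gy)=u(gx)\}.
\]
Let $W=\{y\in E\mid f(gy)=f(y)\}$, so that $\mu(E\setminus W)\to0$. For $x\in W$ we have $C(x)\cap W=C'(x)\cap W$, and $v=v\circ g$ on this set. Removing a proportion $\tau$ of the points of a finite set changes the distribution of a function by at most $2\tau$. Moreover, the sets $C(x)\cap E$ and the sets $C'(x)$ are the classes of two finite measure preserving equivalence relations on $E$. For both of them, the proportion of the class of $x$ lying outside $W$ has integral $\mu(E\setminus W)$ over $E$. It follows that
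\[
\int_E\big\|p^{gE}_{gx}-p^E_x\big\|\,d\mu(x)\leq6\,\mu(E\setminus W)\to0.
\]
Altogether, $\int_E\norm{p_{gx}-p_x}\,d\mu(x)\to0$. Since $\Delta_h(x)=\norm{p_{gx}-p_x}$ for $x\in W$, we get $\int_E\Delta_h\,d\mu\to0$. As $g$ runs through $\Gamma$, the sets $E$ cover $X_h$. Since $\Delta_h\leq2$, the second assertion follows.
\end{proof}

We now prove a converse: the two consequences above allow us to rearrange a pattern so that it becomes almost invariant. Note that $F'$ is a subset of $\Gamma$, whereas $F$ may be any finite subset of $G$.

\begin{lemma}\label{lem:rearrange}
For every finite $F\subset G$ and $\eps>0$, there are a finite $F'\subset\Gamma$ and $\eta>0$ with the following property. Let $(u,v)$ be a pattern such that
\begin{enumerate}[nolistsep]
\item $u$ is $(F,\eta)$-invariant, and
\item $(u,v)\circ\pi$ is $(F',\eta)$-invariant for some $\pi\in[\cK]$.
\end{enumerate}
Then there is $\rho\in[\cK]$ such that $u\circ\rho=u$ and $(u,v)\circ\rho$ is $(F,\eps)$-invariant.
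\end{lemma}
\begin{proof}
Let $(u_i,v_i)$ be patterns satisfying (1) and (2) with $\eta=1/i$ and with sets $F'_i$ increasing to $\Gamma$. It suffices to show that $\rho$ exists for all large $i$.

By Lemma~\ref{lem:statistics}, \eqref{eq:natural}, and the $\cK$-invariance of $X_h$, the data of $(u_i,v_i)$ satisfy $n_i\to\infty$ in measure and $\int_{X_h}\Delta_{h,i}\,d\mu\to0$ for all $h$. Let $g\in F$. On the subset $\{x\mid q(g,x)=h\}$ of $X_h$ we have $\norm{p_{i,gx}-p_{i,x}}=\Delta_{h,i}(x)$, unless $u_i(gx)\neq u_i(x)$. Using (1) and summing over $h$ by dominated convergence, we obtain
\begin{equation}\label{eq:pinv}
\int\norm{p_{i,gx}-p_{i,x}}\,d\mu(x)\to0\quad\text{for all }g\in F.
\end{equation}

Put $\delta=\eps/(|F|+4)$. Choose $m$ such that $t_m$ is $(F,\delta)$-invariant. Then choose $L$ such that the set of $x$ with $|\{y\in[x]_\cK\mid t_m(y)=t_m(x)\}|>L$ has measure less than $\delta$. These choices do not depend on $i$.

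Now fix $i$ and drop it from the notation. For $l>m$ let $w=(\alpha_{(m,l]},\beta_{(m,l]})$, and call the level sets of $w$ inside a cell \textit{blocks}. The map $w$ has finite range and is $(F,\delta)$-invariant. Since cells are finite, we can take $l$ so large that the union of the blocks with more than $L$ points has measure less than $\delta$. For each value $z$ of $w$ take a selector $S_z$ on the range of $v$, all independent, and define the random map
\[
\tilde v(x)\coloneqq S_{w(x)}(p_x).
\]
By Lemma~\ref{lem:sampling}, for $g\in F$ we have
\begin{equation}\label{eq:vinv}
\bE\,\mu(\{\tilde v\circ g\neq\tilde v\})\leq\delta+\int\norm{p_{gx}-p_x}\,d\mu(x).
\end{equation}

Let $\tilde p_x$ be the distribution of $\tilde v$ on $C(x)$. Fix a cell $C$, with distributions $p$ and $\tilde p$. The map $\tilde v$ is constant on each block $P\subset C$, and its values on the different blocks of $C$ are independent with law $p$. For every value $s$,
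\[
|C|\,(\tilde p(s)-p(s))=\sum_{P\subset C}|P|\,\big(1_{\{\tilde v(P)=s\}}-p(s)\big).
\]
A block with $|P|>L$ contributes at most $2|P|$ to $|C|\norm{\tilde p-p}$. Write $n_s=|C|p(s)$. The sum over the remaining blocks has mean zero and variance at most $Ln_s$, so its expected absolute value is at most $\min\{2n_s,\sqrt{Ln_s}\}$. Summing over $s$ and integrating gives
\begin{equation}\label{eq:LLN}
\bE\int\norm{\tilde p_x-p_x}\,d\mu(x)\leq2\delta+\int\min\big\{2,\sqrt{L/n(x)}\big\}\,d\mu(x).
\end{equation}

If $i$ is large, then by \eqref{eq:pinv}, \eqref{eq:vinv} and \eqref{eq:LLN} some realization of $\tilde v$ satisfies
\[
\sum_{g\in F}\mu(\{\tilde v\circ g\neq\tilde v\})+\int\norm{\tilde p_x-p_x}\,d\mu(x)\leq(|F|+3)\delta.
\]
Each cell $C$ has a permutation $\rho$ such that $v\circ\rho=\tilde v$ at all but $\frac12|C|\norm{\tilde p-p}$ of its points. As the cells form a finite Borel equivalence relation, these permutations can be chosen measurably. They define $\rho\in[\cK]$ with $u\circ\rho=u$, and $(u,v)\circ\rho$ is $(F,\frac1i+(|F|+3)\delta)$-invariant. For $i\geq1/\delta$ this is what we wanted.
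\end{proof}

We will apply Lemma~\ref{lem:rearrange} to $G$ and to $\Gamma$ in turn. Choose recursively finite sets $F_j$ and numbers $0<\eps_j\leq1/j$, for $j\geq1$, with $F_j\subset G$ for odd $j$ and $F_j\subset\Gamma$ for even $j$. Let $F_j'\subset\Gamma$ and $\eta_j$ be provided by Lemma~\ref{lem:rearrange} for $(F_j,\eps_j)$. We require that
\begin{equation}\label{eq:constants}
F_j'\subset F_{j+1},\qquad F_j\subset F_{j+2},\qquad\eps_{j+1},\eps_{j+2}\leq\eta_j/2,
\end{equation}
that the sets $F_j$ with $j$ odd exhaust $G$, and that those with $j$ even exhaust $\Gamma$. Put
\[
f_j\coloneqq\begin{cases}(\alpha,\beta_{>m_j})&\text{if $j$ is odd,}\\(\alpha_{>m_j},\beta_{>m_j})&\text{if $j$ is even,}\end{cases}
\]
where $m_j$ is so large that $f_j$ is $(F_{j+1},\eps_{j+1})$-invariant. For odd $j$ this is possible because $F_{j+1}\subset\Gamma$ and $\alpha$ is $\Gamma$-invariant.

\begin{proposition}\label{prop:backforth}
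For every $k\geq1$ there is $\pi_k\in[\cK]$ such that
\begin{enumerate}[nolistsep]
\item $f_j\circ\pi_k$ is $(F_j,\eps_j)$-invariant for all even $j\leq k$, and
\item $f_j\circ\pi_k^{-1}$ is $(F_j,\eps_j)$-invariant for all odd $j\leq k$.
\end{enumerate}
\end{proposition}
\begin{proof}
Choose $N\geq m_1,\dots,m_k$ such that $t_N$ is both $(F_{k+1},\eps_{k+1})$-invariant and $(F_{k+2},\eps_{k+2})$-invariant. For $j\leq k$, let $v_j$ be obtained from $f_j$ by deleting all coordinates beyond the $N$-th. Then $v_j$ has finite range and is $(F_{j+1},\eps_{j+1})$-invariant, and $f_j$ is a function of $(t_N,v_j)$.

For $j=k+1,k,\dots,1$, we construct $\sigma_j\in[\cK]$ and maps $u_j$ and $u_j^*=u_j\circ\sigma_j$ on $X$ such that
\begin{enumerate}[label=(\alph*),nolistsep]
\item $u_j$ is $(F_j,\eps_j)$-invariant, and $u_j^*$ is $(F_{j+1},2\eps_{j+1})$-invariant;
\item $t_N$ is a function of $u_j$, and also a function of $u_j^*$;
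\item if $j\leq k$, then $u_j^*=(u_{j+1},v_j)$, and $u_j$ is a pair with first component $u_{j+1}^*$.
\end{enumerate}
Start with $\sigma_{k+1}=\id$ and $u_{k+1}=t_N$. Suppose that stage $j+1$ is done, and consider the pattern
\[
(u,v)\coloneqq(u_{j+1},v_j)\circ\sigma_{j+1}.
\]
By (a) and \eqref{eq:constants}, the map $u=u^*_{j+1}$ is $(F_j,\eta_j)$-invariant, and $(u,v)\circ\sigma_{j+1}^{-1}=(u_{j+1},v_j)$ is $(F_j',\eta_j)$-invariant. Take $\rho$ from Lemma~\ref{lem:rearrange}, and put $u_j=(u,v)\circ\rho$ and $\sigma_j=(\sigma_{j+1}\rho)^{-1}$. Then (c) holds because $u\circ\rho=u$, and (a) and (b) follow.

If $j\leq k$ and $\tau\in[\cK]$ satisfies $u_j\circ\tau=u_j^*$, then comparing first components in (c) gives $u_{j+1}^*\circ\tau=u_{j+1}$, that is, $u_{j+1}\circ\tau^{-1}=u_{j+1}^*$. So $\pi_k\coloneqq\sigma_1$ satisfies
\[
u_j^*\circ\pi_k^{-1}=u_j\ \text{ for odd }j,\qquad u_j^*\circ\pi_k=u_j\ \text{ for even }j.
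\]
For $j\leq k$, the map $f_j$ is a function of $u_j^*$ by (b) and (c). The proposition now follows from the invariance of $u_j$ in (a).
\end{proof}

\begin{proposition}\label{prop:OE}
In the setting of Notation~\ref{not:absorb}, the groups $\Gamma$ and $G=\Gamma\times D$ have orbit equivalent free p.m.p.\ actions.
\end{proposition}
\begin{proof}
For $g\in\Gamma$ and $g'\in G$, put
\[
E_k(g,g')\coloneqq\{x\in X\mid\pi_k(gx)=g'\pi_k(x)\}.
\]
By freeness, these sets are pairwise disjoint when $g$ is fixed, and also when $g'$ is fixed.

Fix $g\in\Gamma$ and $\delta>0$. Take an even $j$ with $g\in F_j$ and $\eps_j\leq\delta$, and a finite set $\Phi\subset\Lambda$ which contains $q(g,x)$ for $x$ outside a set of measure $\delta$. Since $f_j$ is finite-to-one on $\cK$-classes, the set
\[
\{g'\in G\mid q(g',y)\in\Phi,\ f_j(g'y)=f_j(y)\}
\]
is finite for almost every $y$. So it lies in a fixed finite set $\Psi\subset G$ for $y$ outside a set of measure $\delta$. Now let $k\geq j$ and $y=\pi_k(x)$, and define $g'$ by $\pi_k(gx)=g'y$. Then $q(g',y)=q(g,x)$ because $\pi_k\in[\cK]$. Also $f_j(g'y)=f_j(y)$ for $x$ outside a set of measure $\delta$, by Proposition~\ref{prop:backforth}(1). Hence
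\begin{equation}\label{eq:tight1}
\sum_{g'\in\Psi}\mu(E_k(g,g'))\geq1-3\delta\quad\text{for all }k\geq j.
\end{equation}
Next fix $g'\in G$, and apply the same reasoning to $\pi_k^{-1}$ and an odd $j$ with $g'\in F_j$ and $\eps_j\leq\delta$. In this case $\alpha$ is a component of $f_j$, so that an element $g\in G$ with $f_j(gx)=f_j(x)$ necessarily lies in $\Gamma$. We obtain a finite set $\Psi'\subset\Gamma$ with
\begin{equation}\label{eq:tight2}
\sum_{g\in\Psi'}\mu(E_k(g,g'))\geq1-3\delta\quad\text{for all }k\geq j.
\end{equation}

Let $\omega$ be a free ultrafilter on $\N$. The tracial ultrapower $L^\infty(X)^\omega$ carries the action of $G$, the trace preserving automorphism $\Pi((a_k)_k)=(a_k\circ\pi_k)_k$, and the projections $e(g,g')=(1_{E_k(g,g')})_k$. By \eqref{eq:tight1} and \eqref{eq:tight2},
\[
\sum_{g'\in G}e(g,g')=1\ \text{ for all }g\in\Gamma,\qquad\sum_{g\in\Gamma}e(g,g')=1\ \text{ for all }g'\in G.
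\]
Moreover, $e(g,g')\,(\Pi(a)\circ g)=e(g,g')\,\Pi(a\circ g')$ for all $a\in L^\infty(X)^\omega$. Consider the smallest von Neumann subalgebra which contains $L^\infty(X)$ and all $e(g,g')$, and is invariant under $G$ and $\Pi^{\pm1}$. It is countably generated, and so has the form $L^\infty(X')$ for a standard probability space $X'$. We obtain a p.m.p.\ action $G\act X'$, which is free because it factors onto $G\act X$, and a p.m.p.\ automorphism $\pi$ of $X'$ with $\pi(gx)=g'\pi(x)$ on the support of $e(g,g')$. The two partitions of unity give $\pi(\Gamma x)=G\pi(x)$ for almost every $x\in X'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mthm:absorb}]
$(1)\Rightarrow(2)$. Let $\Omega$ be a free coupling of $\Gamma$ and $\Lambda\times\Z$, where $\Lambda$ is a copy of $\Gamma$. Let $X$ be a fundamental domain for $\Lambda\times\Z$, with cocycle $(q,r)$. Then (a) holds by Section~\ref{ssec:couplings}. Apply Poincar\'e recurrence to the action of $\Z$ on the finite measure space $\Omega/\Gamma$. For almost every $x\in X$, there are infinitely many $n\in\Z$ such that $ngx\in X$ for some $g\in\Gamma$. Such a $g$ satisfies $q(g,x)=e$ and $r(g,x)=n$, so (b) holds.

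$(2)\Rightarrow(1)$. After taking the product with a free action, we may assume that $\Gamma\act X$ is free. By Lemma~\ref{lem:kernel}, we may restrict to an invariant set on which all classes of $\ker q$ are infinite. Then $B$ is infinite by (a). Let $B$ act freely on $Y$ with the same orbits as $D$. Let $\Gamma$ act on $X_0=X\times Y$ by $g(x,y)=(gx,r(g,x)y)$, lift $q$ to $X_0$, and put $\beta(x,y)=y$. Since $\beta(g(x,y))=\beta(x,y)$ exactly when $r(g,x)=e$, condition (a) says that $\beta$ is finite-to-one on the classes of $\ker q$. We are now in the setting of Notation~\ref{not:absorb}, and Proposition~\ref{prop:OE} gives $\Gamma\sim\Gamma\times D\sim\Gamma\times\Z$.
\end{proof}

\section{Couplings of stabilized groups}\label{sec:couplings}

Throughout this section, $A$ and $B$ are infinite amenable groups and $(\Omega,\mu)$ is a free ergodic coupling of $\Gamma\times A$ and $\Lambda\times B$. Theorem~\ref{mthm:cancel} will follow from two facts about the action of the mixed product $\Lambda\times A$.

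\begin{proposition}\label{prop:smooth}
If $\Lambda$ does not absorb $\Z$, then $\Lambda\times A\act\Omega$ is smooth.
\end{proposition}
\begin{proof}
Let $X'$ be a fundamental domain for $\Gamma\times A$, and let $(q',r'):\Lambda\times X'\to\Gamma\times A$ be the restriction to $\Lambda$ of the associated cocycle. Its kernel is finite, so $\ker q'$ is finite by Theorem~\ref{mthm:absorb}. For $x\in X'$, $h\in\Lambda$ and $a\in A$, we have $hax\in X'$ if and only if $q'(h,x)=e$ and $r'(h,x)=a$. Thus $X'$ meets almost every $(\Lambda\times A)$-orbit in a finite set. The same holds for the translates of $X'$ under $\Gamma\times A$, which normalizes $\Lambda\times A$, and these translates cover $\Omega$.
\end{proof}

\begin{proposition}\label{prop:covolume}
If $\Lambda\times A\act\Omega$ is smooth and $Z\coloneqq\Omega/(\Lambda\times A)$ has infinite measure, then $\Gamma$ absorbs $\Z$.
\end{proposition}

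We assume the hypotheses of Proposition~\ref{prop:covolume} until its proof is complete. By ergodicity,
\begin{equation}\label{eq:noinv}
\text{every nonnegative $(\Gamma\times B)$-invariant function in $L^1(Z)$ is zero.}
\end{equation}
We first replace $A$ and $B$ by copies of $D$. Let both groups act freely on $Y$ with the same orbits as $D$. On $\Omega\times Y\times Y$, let $A$ act diagonally on the first two coordinates, $B$ diagonally on the first and third, and $\Gamma\times\Lambda$ on the first only. This is again a free coupling, and $\Lambda\times A$ is smooth on it. It need not be ergodic, but it satisfies \eqref{eq:noinv}, as one sees by integrating out $Y\times Y$. Now let $d\in D$ act by
\[
(z,y,y')\mapsto(az,d+y,y'),\quad\text{where $a\in A$ is determined by }ay=d+y.
\]
This action has the same orbits as that of $A$, and commutes with $\Gamma\times\Lambda\times B$. We do the same for $B$. These changes affect neither fundamental domains nor \eqref{eq:noinv}. We may therefore work in the following setting.

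\begin{notation}\label{not:coupling}
The groups $A$ and $B$ are copies of $D$, with subgroups $A_n$ and $B_n$ corresponding to $D_n$. The coupling $\Omega$ is free, $\Lambda\times A$ is smooth, and \eqref{eq:noinv} holds. There are maps $\alpha,\beta:\Omega\to Y$ such that $\alpha$ is $A$-equivariant, $\beta$ is $B$-equivariant, and each is invariant under the other three groups.

Let $X$ be a fundamental domain for $\Lambda\times B$, normalize $\mu(X)=1$, and let $(q,r):(\Gamma\times A)\times X\to\Lambda\times B$ be the associated cocycle. For $m\geq0$, let $\cK_m$ be the finite subequivalence relation of the induced orbit relation on $X$ defined by the conditions $q=e$ and $r\in B_m$. Put
\[
\kappa_m(x)\coloneqq|[x]_{\cK_m}|,\qquad\lambda_m(x)\coloneqq|\{a\in A\mid r(a,x)\in B_m\}|.
\]
\end{notation}

The infinite measure of $Z$ enters through the next lemma, which says that the image in $B$ of an $A$-orbit has density zero.

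\begin{lemma}\label{lem:density}
The functions $2^{-m}\lambda_m$ converge in measure to $0$. The functions $2^{-m}\kappa_m$ converge in measure to a function which is positive almost everywhere on $X$.
\end{lemma}
\begin{proof}
For a measure preserving action of $B$ on a $\sigma$-finite space, let $P_m$ be the operator of averaging over $B_m$. These operators are decreasing projections on $L^2$ and positive contractions on $L^1$. So the orthogonal projection onto the $B$-invariant vectors extends from $L^1\cap L^2$ to a positive contraction $P$ on $L^1$, and $P_mf\to Pf$ in measure for every $f\in L^1$. The function $Pf$ is $B$-invariant, and $P(f\circ b)=Pf$ for $b\in B$.

Apply this to $Z$. For $E\subset\Omega$ of finite measure, let $f_E(z)$ be the number of points of $E$ in the $(\Lambda\times A)$-orbit $z$. Then the image of $\mu|_E$ in $Z$ is $f_E\,d\mu$, and in particular $f_E\in L^1(Z)$. If $x\in X$ has image $\bar x\in Z$, then
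\[
2^m(P_mf_X)(\bar x)=|\{(a,h,b)\in A\times\Lambda\times B_m\mid hbax\in X\}|=\lambda_m(x).
\]
For $g\in\Gamma$, the set $gX$ is another fundamental domain for $\Lambda\times B$. Hence there is a partition $X=\bigsqcup_{h,b}X_{h,b}$ with $gX=\bigsqcup_{h,b}hbX_{h,b}$, and
\[
f_X\circ g^{-1}=f_{gX}=\sum_{h,b}f_{X_{h,b}}\circ b^{-1}.
\]
Applying $P$, which commutes with $\Gamma$, we find that $Pf_X$ is $\Gamma$-invariant. So $Pf_X=0$ by \eqref{eq:noinv}, which proves the first assertion.

For the second, use $Z'=\Omega/(\Gamma\times A)$ and the function $f'\in L^1(Z')$ counting the points of $X$ in an orbit. As before, $2^m(P_mf')(\bar x)=\kappa_m(x)$, and the image of $\mu|_X$ in $Z'$ is $f'\,d\mu$. Since $Z'$ has finite measure, $P$ is now a conditional expectation, and so $Pf'>0$ almost everywhere on $\{f'>0\}$.
\end{proof}

From here on we only use the induced action $\Gamma\times A\act X$, which we denote by juxtaposition. It is free, and for $g\in\Gamma$ and $a\in A$ it satisfies
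\[
\alpha(gax)=a+\alpha(x),\qquad\beta(gax)=r(ga,x)+\beta(x).
\]
By a \textit{random map} $s:X\to X$ we mean a map depending measurably on a parameter in a standard probability space. The symbol $\bP$ refers to choosing the parameter at random and, independently, a point $x$ with law $\mu$.

\begin{lemma}\label{lem:section}
Let $F\subset\Gamma$ be finite, $\eps>0$, and $N\geq1$. There is a random map $s:X\to X$ with $s(x)\in Ax$ for all $x$, such that
\begin{enumerate}[nolistsep]
\item $s(x)$ has law $\mu$,
\item $\bP(s(gx)\neq gs(x))\leq\eps$ for all $g\in F$, and
\item with probability at least $1-\eps$, there are at least $N$ elements $g\in\Gamma$ with $q(s(gx),s(x))=e$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take $0<\delta<1$ with $6\delta\leq\eps$, and put $L=\log(1/\delta)$. By Lemma~\ref{lem:density}, there is $\theta>0$ with $\mu(\{\kappa_m<\theta2^m\})<\delta$ for all large $m$. By the same lemma we can fix such an $m$ for which, in addition, $\beta_{>m}$ is $(F,\delta)$-invariant and
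\[
\mu(\{\lambda_m>M\})<\delta,\quad\text{where }M\coloneqq\frac{\delta\,\theta\,2^m}{LN}.
\]
Let $\cK'$ be the intersection of $\cK_m$ with the orbit relation of $\Gamma\times A_k$. We fix $k$ so large that
\begin{equation}\label{eq:large}
\mu(\{x\mid|[x]_{\cK'}|<\theta2^m\})<\delta.
\end{equation}
Finally, we fix $l>m$ so large that $v\coloneqq\beta_{(m,l]}$ satisfies
\begin{equation}\label{eq:small}
\mu(\{x\mid|\{a\in A_k\mid v(ax)=v(x)\}|>M\})<\delta.
\end{equation}
This is possible because, as $l\to\infty$, the cardinality in question decreases to a number which is at most $\lambda_m(x)$. The map $v$ has finite range, is $\cK'$-invariant, and is $(F,\delta)$-invariant.

Let $p_x$ be the distribution of $v$ on the finite orbit $A_kx$. If $p_x(t)>0$, let $p_{x,t}$ be the distribution of $\alpha_{\leq k}$ on $\{y\in A_kx\mid v(y)=t\}$. Note that $\alpha_{\leq k}$ is injective on $A_kx$. Take independent selectors $S$ and $S'$ on the ranges of $v$ and $\alpha_{\leq k}$, and let $(\xi_t)_t$ be the exponential variables defining $S$. Put $t(x)=S(p_x)$, and let $s(x)$ be the unique point of $A_kx$ with
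\[
\alpha_{\leq k}(s(x))=S'(p_{x,t(x)}).
\]
Then $v(s(x))=t(x)$, and $s$ is constant on $A_k$-orbits. For each fixed $x$, the point $s(x)$ is uniformly distributed on $A_kx$. This gives (1).

For (2), let $J_x$ be the joint distribution of $(v,\alpha_{\leq k})$ on $A_kx$. An element $g\in F$ maps $A_kx$ onto $A_kgx$ and preserves $\alpha$, so $\int\norm{J_{gx}-J_x}\,d\mu(x)\leq2\delta$. For the same reason, $s(gx)=gs(x)$ whenever both selections agree at $x$ and at $gx$. By Lemma~\ref{lem:sampling}, for fixed $x$ this fails with probability at most
\[
\norm{p_{gx}-p_x}+\sum_t\min\{p_x(t),p_{gx}(t)\}\,\norm{p_{gx,t}-p_{x,t}}\leq3\norm{J_{gx}-J_x}.
\]
Here we used that the term indexed by $t$ is at most $\norm{J_{gx}(t,\cdot)-J_x(t,\cdot)}+|p_{gx}(t)-p_x(t)|$. Integrating over $x$ gives (2).

For (3), consider the random sets
\[
T\coloneqq\{y\in X\mid s(y)=y\},\qquad U\coloneqq\{y\in X\mid\xi_{v(y)}\leq LM2^{-k}\}.
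\]
For every value of the parameter, $T$ is a fundamental domain for $A_k$, and $s_*\mu=2^k\mu|_T$. The set $U$ is $\cK'$-invariant, and $\bE\,\mu(U)\leq LM2^{-k}$. By Lemma~\ref{lem:sampling}, we have $\xi_{t(x)}\leq Lp_x(t(x))$ with probability $1-\delta$. By (1) and \eqref{eq:small}, applied at the point $s(x)$, we have $p_x(t(x))\leq M2^{-k}$ with probability at least $1-\delta$. Hence
\[
\bP(s(x)\notin U)\leq2\delta.
\]
Call $y\in T\cap U$ \textit{bad} if $[y]_{\cK'}$ has at least $\theta2^m$ points, fewer than $N$ of which lie in $T$. Bad points occupy a proportion at most $N/(\theta2^m)$ of each $\cK'$-class in $U$. Therefore
\[
\bP(s(x)\text{ is bad})\leq2^k\cdot\frac{N}{\theta2^m}\cdot\bE\,\mu(U)\leq\frac{NLM}{\theta2^m}=\delta.
\]
Together with (1) and \eqref{eq:large}, this shows that with probability at least $1-4\delta$, the class $[s(x)]_{\cK'}$ contains at least $N$ points of $T$. Each of them lies in $A_kgx$ for some $g\in\Gamma$, and so equals $s(gx)$. Since $\cK'\subset\ker q$, we obtain (3).
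\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:covolume}]
We will compose the maps from Lemma~\ref{lem:section} and pass to a limit in Monod's space of randomorphisms \cite{Mo06}. Let $W$ be the space of maps $w=(w_\Lambda,w_B):\Gamma\to\Lambda\times B$ with $w(e)=e$. The group $\Gamma$ acts on $W$ by $(g\cdot w)(g')=w(g'g)w(g)^{-1}$, and $(g,w)\mapsto w(g)$ is a cocycle. By Theorem~\ref{mthm:absorb}, it suffices to find an invariant probability measure $\nu$ on $W$ for which, almost surely, $w^{-1}(e)$ is finite and $w_\Lambda^{-1}(e)$ is infinite.

Let $s_1,s_2,\dots$ be random maps given by Lemma~\ref{lem:section}, with independent parameters. Put $\sigma_0=\id$ and $\sigma_n=s_1\circ\dots\circ s_n$. The point $s_n(x)$ has law $\mu$ and is independent of the parameters of $s_1,\dots,s_{n-1}$. So $\sigma_n(x)$ has law $\mu$, by induction. Let $\nu_n$ be the law of the random element
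\begin{equation}\label{eq:wn}
g\mapsto(q,r)(\sigma_n(gx),\sigma_n(x))
\end{equation}
of $W$. Replacing $x$ by $gx$ applies $g$ to this element, so $\nu_n$ is $\Gamma$-invariant.

\textbf{Claim.} The maps $s_n$ and finite sets $F_0\subset F_1\subset\cdots$ exhausting $\Gamma$ can be chosen so that, for all $n\geq1$,
\begin{enumerate}[label=(\alph*),nolistsep]
\item $|\nu_n(E)-\nu_{n-1}(E)|\leq2^{-n}$ for all events $E$ depending only on $w|_{F_{n-1}}$, and
\item $\nu_n(\{w\mid|F_n\cap w_\Lambda^{-1}(e)|\geq n\})>1-2^{-n}$.
\end{enumerate}

\textit{Proof of the Claim.} Put $F_0=\{e\}$, and suppose that $s_1,\dots,s_{n-1}$ and $F_{n-1}$ have been chosen. Take a finite set $\Phi\subset\Lambda$ with $\bP(q(\sigma_{n-1}(x),x)\notin\Phi)\leq2^{-n-2}$. Let $s_n$ be given by Lemma~\ref{lem:section} for
\[
F=F_{n-1},\qquad\eps=2^{-n-2}/|F_{n-1}|,\qquad N=2^{n+2}\,n\,|\Phi|.
\]
If $s_n(gx)=gs_n(x)$ for all $g\in F_{n-1}$, then on $F_{n-1}$ the map \eqref{eq:wn} agrees with the corresponding map for $\sigma_{n-1}$ at the point $s_n(x)$. The latter has law $\nu_{n-1}$, so (a) holds.

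For (b), work on the product of $X$ with the parameter spaces, where $\Gamma$ acts on $X$ only. The pairs $(gx,x)$ with $q(s_n(gx),s_n(x))=e$ form a p.m.p.\ equivalence relation $\cE$. Outside a set of measure $2^{-n-2}$, its classes have at least $N$ points. Put
\[
\chi(x)\coloneqq q(\sigma_{n-1}(s_n(x)),s_n(x)).
\]
Then $\chi\in\Phi$ outside a set of measure $2^{-n-2}$. If $(gx,x)\in\cE$ and $\chi(gx)=\chi(x)$, the cocycle identity gives $q(\sigma_n(gx),\sigma_n(x))=e$. In each $\cE$-class, at most $n|\Phi|$ points have a value of $\chi$ which lies in $\Phi$ and is taken fewer than $n$ times on that class. By Section~\ref{ssec:cocycles}, such points in classes of size at least $N$ form a set of measure at most $n|\Phi|/N=2^{-n-2}$. Hence $|w_\Lambda^{-1}(e)|\geq n$ with $\nu_n$-probability at least $1-3\cdot2^{-n-2}$, and every sufficiently large $F_n$ satisfies (b). This proves the Claim.

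By (a), the marginals of $\nu_n$ on every finite subset of $\Gamma$ converge in total variation. Their limits define a probability measure $\nu$ on $W$. It is $\Gamma$-invariant, because $(g\cdot w)|_F$ depends only on $w|_{Fg\cup\{g\}}$. By (a) and (b), we have $|w_\Lambda^{-1}(e)|\geq n$ with $\nu$-probability at least $1-2^{1-n}$. So $w_\Lambda^{-1}(e)$ is almost surely infinite.

On the other hand, the points $\sigma_n(gx)\in Agx$, for $g\in\Gamma$, are pairwise distinct. Thus the map \eqref{eq:wn} takes the value $e$ at most $\kappa_0(\sigma_n(x))$ times. For all finite $F\subset\Gamma$ and all $j$, it follows that
\[
\nu(\{w\mid|F\cap w^{-1}(e)|>j\})=\lim_n\nu_n(\{w\mid|F\cap w^{-1}(e)|>j\})\leq\mu(\{\kappa_0>j\}).
\]
Letting first $F$ increase to $\Gamma$ and then $j\to\infty$, we see that $w^{-1}(e)$ is almost surely finite.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mthm:cancel}]
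Since $A\sim B\sim\Z\sim\Z^2$, each of (1), (2) and (3) implies $\Gamma\times A\sim\Lambda\times B$. Conversely, let $\Omega$ be a free ergodic coupling of $\Gamma\times A$ and $\Lambda\times B$. If $\Gamma$ absorbs $\Z$, then $\Gamma\sim\Gamma\times\Z\sim\Lambda\times\Z$, which is (2). If $\Lambda$ absorbs $\Z$, we get (3) in the same way. If neither does, then $\Lambda\times A$ has a fundamental domain of finite measure in $\Omega$, by Propositions~\ref{prop:smooth} and~\ref{prop:covolume}. So does $\Gamma\times A$, by assumption. Therefore $\Omega/A$ is a coupling of $\Gamma$ and $\Lambda$, and (1) holds.
\end{proof}

\section{Negatively curved factors}\label{sec:Creg}

Let $K\in\Creg$, let $K_1$ and $K_2$ be copies of $K$, and let $(\Omega,\mu)$ be a free ergodic coupling of $\Gamma\times K_1$ and $\Lambda\times K_2$. If $H$ and $H'$ are two of these four groups, we write $H\prec H'$ when there is an $(H\times H')$-invariant set $U\subset\Omega$ with $0<\mu(U/H')<\infty$. This is the analogue of intertwining for couplings, cf.\ \cite{Sa09}. Every translate of $U$ under the fourfold product has the same properties, and by ergodicity the translates cover $\Omega$.

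The following lemma is proved by the argument of \cite[Section~5.1]{MS06}, which we recall.

\begin{lemma}\label{lem:MS}
We have $\Lambda\prec\Gamma$ or $K_2\prec\Gamma$. Likewise, $\Gamma\prec\Lambda$ or $K_1\prec\Lambda$.
\end{lemma}
\begin{proof}
We use two facts about unitary representations on separable Hilbert spaces. First, induction through a coupling is injective on second bounded cohomology \cite[Section~4]{MS06}. Second, for a representation $\mathcal H$ of $G_1\times G_2$, the product formula of Burger and Monod (\cite{BM02}, see also \cite[Section~3]{MS06}) states that
\[
H^2_b(G_1\times G_2,\mathcal H)\cong H^2_b(G_1,\mathcal H^{G_2})\oplus H^2_b(G_2,\mathcal H^{G_1}).
\]
Since $K_1$ is a retract of $\Gamma\times K_1$, we have $H^2_b(\Gamma\times K_1,\ell^2K_1)\neq0$. The representation of $\Lambda\times K_2$ induced from $\ell^2K_1$ is $L^2(\Omega/\Gamma)$. By the two facts, it contains a nonzero function which is invariant under $\Lambda$ or under $K_2$. A suitable superlevel set of its absolute value witnesses $\Lambda\prec\Gamma$ or $K_2\prec\Gamma$. The second assertion is symmetric.
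\end{proof}

\begin{lemma}\label{lem:diagonal}
If $K_2\prec\Gamma$, then $\Gamma\times\Delta$ has a fundamental domain of finite measure in $\Omega$, where $\Delta<K_1\times K_2$ is the diagonal subgroup.
\end{lemma}
\begin{proof}
The group $K_1$ has a fundamental domain of finite measure in $\Omega/\Gamma$. Let $U\subset\Omega/\Gamma$ be a $K_2$-invariant set of finite positive measure. The function $z\mapsto|K_1z\cap U|$ is finite and $(K_1\times K_2)$-invariant. After shrinking $U$, we may therefore assume that it is bounded by some $M$. Let $U_1,U_2,\dots$ be the $\Lambda$-translates of $U$. By ergodicity, the sets $K_1U_i$ cover $\Omega/\Gamma$. So
\[
V\coloneqq\bigcup_i\Big(U_i\setminus\bigcup_{j<i}K_1U_j\Big)
\]
is a $K_2$-invariant set which meets almost every $K_1$-orbit in at least one and at most $M$ points. In particular, $V$ has finite measure. By $K_2$-invariance, $(k,k)z\in V$ if and only if $(k,e)z\in V$. Thus $V$ also meets almost every $\Delta$-orbit in a nonempty finite set, and hence contains a fundamental domain for $\Delta$.
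\end{proof}

\begin{proof}[Proof of Theorem~\ref{mthm:Creg}]
We first show that $\Lambda\prec\Gamma$ and $K_1\prec\Lambda$ cannot both hold. Otherwise, after translating, we find respective witnesses $U$ and $U'$ with $\mu(U\cap U')>0$. The group $K$ is infinite, as it lies in $\Creg$. By Poincar\'e recurrence in $U'/\Lambda$, for almost every $z\in U\cap U'$ there are infinitely many $k\in K_1$ with $kz\in U$. This is impossible, because $K_1\act\Omega/\Gamma$ is smooth and $U/\Gamma$ has finite measure. Symmetrically, $\Gamma\prec\Lambda$ and $K_2\prec\Gamma$ cannot both hold. Lemma~\ref{lem:MS} now leaves two cases.

\textbf{Case 1.} $\Lambda\prec\Gamma$ and $\Gamma\prec\Lambda$. Choose witnesses $U$ and $U'$ with $\mu(U\cap U')>0$. Then $U\cap U'$ is $(\Gamma\times\Lambda)$-invariant, and its quotients by $\Gamma$ and by $\Lambda$ both have finite measure. So it is a coupling of $\Gamma$ and $\Lambda$.

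\textbf{Case 2.} $K_2\prec\Gamma$ and $K_1\prec\Lambda$. By Lemma~\ref{lem:diagonal} and its symmetric version, both $\Gamma\times\Delta$ and $\Lambda\times\Delta$ have fundamental domains of finite measure. So $\Omega/\Delta$ is a coupling of $\Gamma$ and $\Lambda$.
\end{proof}

\end{document}
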